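\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\gF}{\mathbf{F}}
\newcommand{\gA}{\mathbf{A}}
\newcommand{\gM}{\mathbf{M}}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}[1]{\textbf{(#1)}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
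\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Krylov--Safonov estimates for a rough chain]{Krylov--Safonov estimates along a rough chain of differential equations: an almost sharp result}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a chain of differential equations whose first block alone is driven by a Brownian noise. The diffusion coefficient is bounded, uniformly elliptic and merely measurable. The links that carry the noise are Lipschitz and monotone, but need not be $C^1$. In the remaining variables the drift is only H\"older continuous, so that the underlying ODE may be ill posed. We prove Krylov's $L^p$ estimate for such chains, together with the Harnack inequality and H\"older regularity for the associated Kolmogorov equations in nondivergence form. The H\"older exponents required of the drift cannot be lowered. It follows that weak solutions exist for measurable coefficients, and that every strong Markov family of solutions is strong Feller.
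\end{abstract}

\maketitle

\section{Introduction and Main Results}

We study the smoothing produced by a Brownian noise of measurable intensity which enters the first of $n\ge2$ equations and reaches the others only through non-smooth drifts:
\begin{equation}\label{SYST}
\begin{array}{l}
dX^1_t=b_t\,dt+\sigma_t\,dW_t,\\
dX^2_t=F_2(t,X^1_t,\dots,X^n_t)\,dt,\\
dX^3_t=F_3(t,X^2_t,\dots,X^n_t)\,dt,\\
\quad\vdots\\
dX^n_t=F_n(t,X^{n-1}_t,X^n_t)\,dt.
\end{array}
\end{equation}
The block $X^i$ takes values in $\R^{d_i}$ and $W$ is a $d_1$-dimensional Brownian motion. When $b$ and $a:=\frac12\sigma\sigma^*$ are functions of $(t,\x)$, $\x=(x_1,\dots,x_n)$, the corresponding backward equation is
\begin{equation}\label{PDE}
\partial_tu+\tr\big(a\,D^2_{x_1}u\big)+\langle b,D_{x_1}u\rangle+\sum_{i=2}^n\langle F_i,D_{x_i}u\rangle=f.
\end{equation}

For a single block, two theorems govern measurable coefficients. Krylov's estimate \cite{Kry80} says that the occupation measure of the process is in the dual of some $L^p$. The theorem of Krylov and Safonov \cite{KS80} says that solutions of \eqref{PDE} satisfy a Harnack inequality and are H\"older continuous. We prove both for \eqref{SYST}--\eqref{PDE}. No continuity is asked of any coefficient of the principal part, that is, neither of $a$ nor of the derivatives $D_{x_{i-1}}F_i$. In the variable $x_j$, $j\ge i$, any H\"older exponent of $F_i$ above $(2i-3)/(2j-1)$ is allowed, and an example shows that this threshold cannot be lowered.

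\subsection*{Measurable coefficients and degenerate noise}

For Kolmogorov operators in divergence form, the theory of De Giorgi, Nash and Moser is well developed. We mention Pascucci and Polidoro \cite{PP04}, Wang and Zhang \cite{WZ09}, Golse, Imbert, Mouhot and Vasseur \cite{GIMV19}, Zhu \cite{Zhu21} for transport terms that are nonlinear in the velocity, and Nystr\"om \cite{Nys26} for weights. These works start from energy estimates, which \eqref{PDE} does not have.

In nondivergence form, the classical starting point is the Alexandrov--Bakelman--Pucci inequality. Its proof needs diffusion in every spatial direction. For linear drifts, Harnack inequalities were obtained with H\"older continuous $a$ by Di Francesco and Polidoro \cite{DP06}, and with continuous $a$ or a Cordes--Landis pinching condition by Abedin and Tralli \cite{AT19}. The measurable case is listed as open in the survey \cite{Sil23}, already for the kinetic model $n=2$, $F_2=x_1$. Very recently, Hao and Zhang \cite{HZ26} obtained Harnack estimates for kinetic equations in nondivergence form. We claim no priority for the kinetic model, and we have not compared their proof with ours. Our subject is the nonlinear chain of arbitrary length with non-Lipschitz transport, for which we know of no result with measurable $a$.

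On the probabilistic side, Delarue and Menozzi \cite{DM10} proved Gaussian bounds for \eqref{SYST} with Lipschitz drift and H\"older continuous $\sigma$. Menozzi \cite{Men18} obtained Krylov estimates and weak uniqueness for continuous $\sigma$. The work closest to ours is that of Chaudru de Raynal and Menozzi \cite{CM22}. They identified the exponents $(2i-3)/(2j-1)$ as the threshold for weak uniqueness, and proved a Krylov estimate above it when $\sigma$ and $D_{x_{i-1}}F_i$ are H\"older continuous.

We take our main idea from \cite{CM22}. Above the threshold, the drift is Lipschitz at the scale of the noise, up to an additive error. It can then be mollified at that anisotropic scale, and \emph{any} Cauchy--Peano solution of the deterministic system can serve as a flow. In \cite{CM22} this feeds a parametrix expansion, which requires continuous coefficients. Here it feeds an entropy estimate and a covering argument, which do not.

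\subsection*{Organization of the paper}
The assumptions and the results are stated below. Section \ref{SEC_TOOLS} explains the strategy and collects the tools. The Krylov estimate is proved in Section \ref{SEC_KRYLOV} and the Harnack inequality in Section \ref{SEC_HARNACK}. Section \ref{SEC_CE} contains the counter example. Two technical lemmas are proved in Appendix \ref{APP}.

\subsection*{Assumptions and main results}
Fix $0<\lambda\le1\le\Lambda$ and put $N:=d_1+\dots+d_n$.

\begin{trivlist}
\item[\A{UE}] The processes $b,\sigma$ are progressively measurable, $|b_t|\le\Lambda$, and $a_t:=\frac12\sigma_t\sigma_t^*$ satisfies $\lambda I\le a_t\le\Lambda I$.

\item[\A{H}] For $2\le i\le n$ there is a $d_{i-1}\times d_i$ matrix $M_i$, of operator norm $|M_i|\le1$, with the following property. Whatever the values of the other variables, $x_{i-1}\mapsto F_i$ is Lipschitz and its derivative lies almost everywhere in the compact convex set
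\[
\mathcal E_i:=\big\{A:\ |A|\le\Lambda,\ \langle AM_i\xi,\xi\rangle\ge\lambda|\xi|^2\text{ for all }\xi\in\R^{d_i}\big\}.
\]

\item[\A{S}] The maps $F_i$ are Borel and $F_i(\cdot,0)$ is locally bounded. There is a nondecreasing $\omega:(0,1]\to\R_+$ with
\begin{equation}\label{DINI}
\int_0^1\omega(r)^2\,\frac{dr}{r}<\infty
\end{equation}
such that, for all $t$ and all $r\in(0,1]$,
\[
|F_i(t,\x)-F_i(t,\y)|\le r^{2i-3}\omega(r)
\]
whenever $x_{i-1}=y_{i-1}$ and $|x_j-y_j|\le r^{2j-1}$ for all $j\ge i$.
\end{trivlist}

We write \A{A} for the three assumptions together. Unless stated otherwise, constants depend only on $n,(d_i),\lambda,\Lambda,\omega$. An \emph{admissible process} is a weak solution of \eqref{SYST} on some interval $[s,\infty)$, started from a deterministic point, with coefficients satisfying \A{UE}. It need not be Markov.

When the $d_i$ are equal and $M_i=I$, \A{H} says that $F_i$ is Lipschitz and strongly monotone in $x_{i-1}$. It also holds for constant surjective matrices $D_{x_{i-1}}F_i$ and their small measurable perturbations. The last condition in \A{S} holds if $F_i$ is $\beta_i^j$-H\"older continuous in $x_j$, uniformly in the other variables, with
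\begin{equation}\label{HOLDER}
\beta_i^j>\frac{2i-3}{2j-1},\qquad 2\le i\le j\le n .
\end{equation}
It even holds for the moduli $s^{(2i-3)/(2j-1)}|\log s|^{-\gamma}$ with $\gamma>1/2$.

Set $\gF:=(0,F_2,\dots,F_n)$ and
\[
\T_r:=\diag\big(r^{2i-1}I_{d_i}\big)_{1\le i\le n},\qquad \nu:=2+\sum_{i=1}^n(2i-1)d_i .
\]

\begin{theorem}[Krylov estimate]\label{THM1}
Assume \A{A}. There are $p\in(\nu,\infty)$ and $C$ such that, for every admissible process $\X$ started at time $s$, every $r\in(0,1]$ and every Borel function $f$,
\begin{equation}\label{KRYLOV}
\E\int_s^{s+r^2}|f|(t,\X_t)\,dt\le C\,r^{2-\nu/p}\,\|f\|_{L^p(\R^{1+N})}.
\end{equation}
\end{theorem}

This value of $p$ is kept throughout. We use a notion of solution which asks for no derivative of $u$.

\begin{definition}\label{DEF_SOL}
Let $\mathcal O\subset\R^{1+N}$ be open and $f\in L^p(\mathcal O)$. A locally bounded Borel function $u$ on $\mathcal O$ is a \emph{supersolution with source $f$} if, for every open $U\Subset\mathcal O$ and every $(s,\x)\in U$, some admissible process started from $(s,\x)$ satisfies
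\[
u(s,\x)\ge\E\Big[u(\tau,\X_\tau)-\int_s^\tau|f|(t,\X_t)\,dt\Big],
\]
where $\tau$ is the exit time of $(t,\X_t)$ from $U$. It is a \emph{solution} if both $u$ and $-u$ are supersolutions.
\end{definition}

A \emph{Peano curve} is any absolutely continuous solution $\bth:\R\to\R^N$ of $\dot\bth=\gF(t,\bth)$. Several of them may pass through one point. The \emph{cylinder} of radius $r$ and center $(t_0,\bth(t_0))$ along $\bth$ is
\[
Q=Q_r(t_0,\bth):=\big\{(t,\x):\ |t-t_0|<r^2,\ |\T_r^{-1}(\x-\bth(t))|<1\big\}.
\]
We write $\rho Q:=Q_{\rho r}(t_0,\bth)$ and $Q^-:=Q_r(t_0-4r^2,\bth)$.

\begin{theorem}[Harnack inequality and H\"older regularity]\label{THM2}
Assume \A{A}. There are positive constants $r_0,K_*,\kappa,\alpha,C$ such that the following holds for every cylinder $Q$ of radius $r\le r_0$.
\begin{enumerate}
\item[(i)] If $u\ge0$ is a supersolution in $K_*Q$ with source $f$, then
\[
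\Big(\frac1{|Q|}\int_Qu^\kappa\Big)^{1/\kappa}\le C\Big(\inf_{Q^-}u+r^{2-\nu/p}\|f\|_{L^p(K_*Q)}\Big).
\]
\item[(ii)] If $u\ge0$ is a solution in $K_*Q$ with source $f$, then
\[
\sup_Qu\le C\Big(\inf_{Q^-}u+r^{2-\nu/p}\|f\|_{L^p(K_*Q)}\Big).
\]
\item[(iii)] If $u$ is a bounded solution in $Q$ with source $f$, then for $0<\rho\le1$
\[
\osc_{\rho Q}u\le C\rho^\alpha\Big(\osc_Qu+r^{2-\nu/p}\|f\|_{L^p(Q)}\Big).
\]
\end{enumerate}
In particular, solutions are locally H\"older continuous for the Euclidean distance.
\end{theorem}

\begin{corollary}\label{COR}
Assume \A{H} and \A{S}. Let $a,b$ be Borel functions of $(t,\x)$ with $\lambda I\le a\le\Lambda I$ and $|b|\le\Lambda$.
\begin{enumerate}
\item[(i)] System \eqref{SYST}, with coefficients $b(t,\X_t)$ and $\sqrt{2a}(t,\X_t)$, has a weak solution from every starting point.
\item[(ii)] Let $u$ be continuous, with $\partial_tu,D_\x u,D^2_{x_1}u\in L^p_{\rm loc}$, and let \eqref{PDE} hold almost everywhere. Then $u$ is a solution in the sense of Definition \ref{DEF_SOL}, so that Theorem \ref{THM2} applies to it.
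\item[(iii)] For every Borel strong Markov family $(\P_{t,\x})$ of weak solutions and every bounded Borel $\varphi$, the function $\E_{t,\x}[\varphi(\X_T)]$ is locally H\"older continuous on $\{t<T\}$.
\end{enumerate}
\end{corollary}

Below the exponents \eqref{HOLDER} there is no interior continuity estimate, even for constant $a$.

\begin{theorem}[Almost sharpness]\label{THM3}
Let $d_1=\dots=d_n=1$, $2\le i\le j\le n$ and $0<\beta<(2i-3)/(2j-1)$. There are $T>0$ and smooth functions $(g_\eta)_{\eta>0}$, all with the same $\beta$-H\"older seminorm, such that the following holds. Equation \eqref{PDE} with $a=\frac12$, $b=f=0$,
\[
F_l=x_{l-1}\quad(l\ne i),\qquad F_i=x_{i-1}+g_\eta(x_j),
\]
has a smooth solution $u_\eta$ on $\{t<T\}$ with $|u_\eta|\le1$ and
\[
u_\eta(0,\eta e_j)-u_\eta(0,-\eta e_j)\ge1 .
\]
\end{theorem}

Let us state what is not claimed. The exponent $p$ is large and not explicit, whereas \cite{CM22} reaches an explicit range under its continuity assumptions. Assumption \A{H} asks for no regularity of $D_{x_{i-1}}F_i$, but it does not cover every convex set of invertible matrices. We do not know whether \eqref{DINI} is necessary. Finally, we prove no uniqueness in law: with measurable $a$ it can fail for a single block \cite{Nad97}.

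\section{Strategy and key tools}\label{SEC_TOOLS}

\textbf{About the Krylov estimate.} We add to $\X_t$ an independent Gaussian vector whose $i$-th block has size $h^{i-1/2}$, and we follow the entropy of the resulting law as a function of both $t$ and $h$. Its derivative in $h$ is a Fisher information, by de Bruijn's identity \cite{Sta59}. Its derivative in $t$ dissipates the same Fisher information, provided that neighbouring blocks of the Gaussian vector are negatively correlated. This twist comes from hypocoercivity \cite{Vil09}.

The price of a measurable $a_t$ is the squared gradient of its conditional expectation given the blurred position. This is the quadratic variation of a bounded martingale in $h$, as in stochastic localization \cite{Eld13}, so it is integrable over all scales. A related principle, that a measurable coefficient is almost constant on small scales when seen from the solution, underlies the theorem of De Philippis and Rindler \cite{DR16}. The drift produces a commutator, which we compute by interpolating along the heat flow as in \cite{AT14}. We are then left with derivatives of the drift mollified at the scale of the noise, the object introduced in \cite{CM22}. The outcome is an $L\log L$ bound. It improves to \eqref{KRYLOV} because it holds at all scales, in the spirit of \cite{FS84}.

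\textbf{About the Harnack inequality.} We follow the scheme of \cite{KS80}: a growth lemma, then a covering argument. The usual stacking of cylinders (see \cite{IS20} for the kinetic version) relies on a volume preserving flow, and here there is none. We replace it by a stopping argument along one Peano curve at a time.

\textbf{Usual notations.} We write \eqref{SYST} as $d\X_t=\gF(t,\X_t)dt+B(b_t\,dt+\sigma_t\,dW_t)$, where $B$ embeds $\R^{d_1}$ as the first block of $\R^N$. Blocks with index $0$ are zero. We often use that $|\T_{Kr}^{-1}\xi|\le K^{-1}|\T_r^{-1}\xi|$ for $K\ge1$.

The constraints in \A{UE} are convex, so admissible processes may be taken on the canonical space. Conditionally on the past up to a bounded stopping time $\tau$, an admissible process is almost surely admissible from $(\tau,\X_\tau)$; see \cite[Theorems 1.2.10 and 6.1.3]{SV79}. We use this without further comment.

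\subsection{Peano curves and their cylinders}

The first lemma is a version, under \A{H} and \A{S}, of the approximate Lipschitz property and the approximate equivalence of flows of \cite{CM22}.

\begin{lemma}\label{LEM_LIP}
Let $r\in(0,1]$. For all $t,\x,\y$ there is a block subdiagonal matrix $A$, with blocks $A_{i,i-1}\in\mathcal E_i$, such that
\begin{equation}\label{APPROX_LIP}
\big|r^2\T_r^{-1}\big(\gF(t,\x)-\gF(t,\y)\big)-A\,\T_r^{-1}(\x-\y)\big|\le C\omega(r)\big(1+|\T_r^{-1}(\x-\y)|\big).
\end{equation}
Through every point there passes a Peano curve. For two Peano curves, $\xi:=\T_r^{-1}(\bth-\bth')$ satisfies
\begin{equation}\label{FLOW}
|\dot\xi|\le C_0r^{-2}(1+|\xi|),\qquad 1+|\xi(t)|\le e^{C_0|t-s|/r^2}\big(1+|\xi(s)|\big).
\end{equation}
For an admissible process started from $(s,\x)$, a Peano curve $\bth$ and $m\ge1$,
\begin{equation}\label{MOMENT}
\E\sup_{s\le t\le s+r^2}|\T_r^{-1}(\X_t-\bth(t))|^m\le C_m\big(1+|\T_r^{-1}(\x-\bth(s))|^m\big).
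\end{equation}
\end{lemma}

\begin{proof}
Cut the segment from $(x_i,\dots,x_n)$ to $(y_i,\dots,y_n)$ into at most $1+|\T_r^{-1}(\x-\y)|$ pieces to which \A{S} applies. This gives
\begin{equation}\label{CHAINING}
|F_i(t,\x)-F_i(t,x_{i-1},y_i,\dots,y_n)|\le r^{2i-3}\omega(r)\big(1+|\T_r^{-1}(\x-\y)|\big).
\end{equation}
Since $\mathcal E_i$ is convex and compact, mollification in $x_{i-1}$ shows that
\[
F_i(t,x_{i-1},y_i,\dots,y_n)-F_i(t,\y)=A_{i,i-1}(x_{i-1}-y_{i-1})
\]
for some $A_{i,i-1}\in\mathcal E_i$. Multiplying both relations by $r^{3-2i}$ yields \eqref{APPROX_LIP}. The field $\gF$ is continuous in $\x$ with linear growth, so Peano curves exist for all times. Bounds \eqref{FLOW} and \eqref{MOMENT} follow from \eqref{APPROX_LIP} and the inequalities of Gronwall and Burkholder.
\end{proof}

The problem is invariant under zooming along a Peano curve. Indeed, for $r\le1$ and $t':=s+r^2t$, the process $\T_r^{-1}(\X_{t'}-\bth(t'))$ is admissible for the drift
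\begin{equation}\label{ZOOM}
\widetilde\gF(t,\xi):=r^2\T_r^{-1}\big[\gF(t',\bth(t')+\T_r\xi)-\gF(t',\bth(t'))\big].
\end{equation}
This drift vanishes at $\xi=0$ and satisfies \A{H} and \A{S} with the same data, since $\omega(r\,\cdot)\le\omega$. The change of variables multiplies Lebesgue measure by $r^{-\nu}$. In particular, $|Q|$ is a constant multiple of $r^\nu$.

\begin{lemma}\label{LEM_VITALI}
There is $K$ with the following properties.
\begin{enumerate}
\item[(i)] If cylinders $Q,Q'$ of radii $r\le1$ and $r'\le2r$ meet, then $Q'\subset KQ$.
\item[(ii)] Any family of cylinders of radii at most $1$ has a countable disjoint subfamily $(Q_l)$ such that the $KQ_l$ cover its union.
\item[(iii)] For almost every point $z$ of a Borel set, the density of the set in cylinders centered at $z$ tends to $1$ as the radius tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the time of a common point, $|\T_r^{-1}(\bth-\bth')|\le1+2^{2n-1}$. By \eqref{FLOW} this quantity stays bounded over the time span of $Q'$, and (i) follows. The usual greedy selection gives (ii). By (ii), the maximal function over centered cylinders is of weak type $(1,1)$ for outer measure. Since these cylinders shrink to their center, (iii) follows.
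\end{proof}

\subsection{Multi-scale Gaussian smoothing and associated controls}\label{SEC_GAUSS}

Given weights $w_2,\dots,w_n>0$, let $k_1:=1$, $k_i:=k_{i-1}/w_i$, and
\[
\bS_h:=\diag\big(k_ih^{i-1/2}I_{d_i}\big),\qquad \D:=\diag\big((i-\tfrac12)I_{d_i}\big),\qquad\text{so that }\partial_h\bS_h=h^{-1}\D\bS_h .
\]
Let $\mathcal A_w$ be the set of block subdiagonal matrices $\gA$ with blocks $\gA_{i,i-1}=w_iA_i$, $A_i\in\mathcal E_i$. Let $\gM$ be the symmetric block tridiagonal matrix with $\gM_{ii}=2I$ and $\gM_{i-1,i}=-M_i$. Then $0\le\gM\le4I$. For $\gA\in\mathcal A_w$, $q\in\R^N$ and $i\ge2$,
\begin{equation}\label{TWIST}
(\gA\gM q)_i=w_iA_i\big(-M_iq_i+2q_{i-1}-M_{i-1}^*q_{i-2}\big).
\end{equation}
By \A{H}, the first term on the right is dissipative.

Let $g_\Gamma$ be the centered Gaussian law with covariance $\Gamma$, or its density. A superscript $\Gamma$ denotes convolution with $g_\Gamma$ in space.

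\begin{lemma}[The drift at the scale of the noise]\label{LEM_MOLL}
Let $h\le1$ and $\bS_h^2\le\Gamma\le2\bS_h^2$. At every point,
\[
h\,\bS_h^{-1}(D\gF^\Gamma)\,\bS_h=\gA+\gR,\qquad \gA\in\mathcal A_w,\quad|\gR|\le C_w\,\omega(\sqrt h),
\]
the first block row of $\gR$ vanishes, and
\[
|\dv\gF^\Gamma|+|\bS_h\nabla\dv\gF^\Gamma|\le C_w\,\omega(\sqrt h)/h .
\]
The constant $C_w$ depends also on the weights.
\end{lemma}

\begin{proof}
The block $D_{x_j}F_i^\Gamma$ vanishes for $j<i-1$. For $j=i-1$ it is an average of elements of $\mathcal E_i$, and these blocks form $\gA$. For $j\ge i$, the integral of $D_{z_j}g_\Gamma$ in $z_j$ is zero, so that
\[
D_{x_j}F_i^\Gamma(t,\x)=\int\big[F_i(t,\x-z)-F_i(t,x_{i-1}-z_{i-1},x_i,\dots,x_n)\big]\otimes D_{z_j}g_\Gamma(z)\,dz .
\]
By \eqref{CHAINING} with $r=\sqrt h$, this is at most $C_w\,\omega(r)\,r^{2i-3-(2j-1)}$ in norm. The same subtraction applies to $D_{x_l}D_{x_j}F_i^\Gamma$ for any $l$, and gives a further factor $r^{-(2l-1)}$. All the claims follow.
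\end{proof}

Now let $X$ be a random vector in $\R^N$ with finite moments of all orders and law $\mu$. Put $H(\Gamma):=\int\mu^\Gamma\log\mu^\Gamma$. Let $(\Gamma(\tau))_{0\le\tau\le\tau_1}$ be a nondecreasing, continuous, piecewise $C^1$ path of covariances, with $\Gamma(0)=0$ and $\Gamma(\tau)$ invertible for $\tau>0$. Let $G$ be an independent centered Gaussian process with independent increments and covariance $\Gamma(\tau)$. Set
\[
Y_\tau:=X+G_\tau,\qquad \zeta_\tau:=(\nabla\log\mu^{\Gamma(\tau)})(Y_\tau).
\]
We call $\zeta_\tau$ the \emph{score} at covariance $\Gamma(\tau)$. The following identities are proved in Appendix \ref{APP}.

\begin{lemma}\label{LEM_GAUSS}
With $\Gamma=\Gamma(\tau)$, $\tau>0$, the following hold.
\begin{enumerate}
\item[(i)] $\E[\zeta_\tau\zeta_\tau^*]\le\Gamma^{-1}$, and $\zeta_{\tau'}=\E[\zeta_\tau|Y_{\tau'}]$ for $\tau'>\tau$. In particular, the second moment of each block of the score decreases when the covariance increases.
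\item[(ii)] $\frac d{d\tau}H(\Gamma)=-\frac12\E\langle\dot\Gamma\zeta_\tau,\zeta_\tau\rangle$.
\item[(iii)] If $\chi$ is a bounded random variable with $(\chi,X)$ independent of $G$, and $\chi_\tau(\y):=\E[\chi|Y_\tau=\y]$, then
\[
\frac d{d\tau}\int\chi_\tau^2\,\mu^\Gamma=-\int\langle\dot\Gamma\nabla\chi_\tau,\nabla\chi_\tau\rangle\,\mu^\Gamma .
\]
\item[(iv)] If $\gF$ is a continuous vector field with linear growth, then
\[
\E\langle\gF(X),\zeta_{\tau_1}\rangle=-\int(\dv\gF^{\Gamma(\tau_1)})\,\mu^{\Gamma(\tau_1)}+\int_{0+}^{\tau_1}\E\big\langle D\gF^{\Gamma}(Y_\tau)\,\dot\Gamma\zeta_\tau,\zeta_{\tau_1}\big\rangle\,d\tau .
\]
\end{enumerate}
\end{lemma}

\section{The Krylov estimate}\label{SEC_KRYLOV}

\subsection{The entropy bound}

The core of the paper is the following uniform integrability of occupation measures.

\begin{proposition}\label{PROP_UI}
For every admissible process started at time $s$, every $r\le1$ and every Borel set $S\subset\R^{1+N}$ with $|S|\le r^\nu/2$,
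\begin{equation}\label{UI}
\E\int_s^{s+r^2}\one_S(t,\X_t)\,dt\le\frac{Cr^2}{\log(r^\nu/|S|)} .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{ZOOM} we may assume that $s=0$, $r=1$, $\X_0=0$ and $\gF(t,0)=0$. By \eqref{MOMENT}, the laws $\mu_t$ of $\X_t$, $t\in[0,1]$, have bounded moments of all orders. We write $H_t(\Gamma)$ for the entropy of $\mu_t^\Gamma$.

We choose below, in this order, small numbers $\varepsilon\le1/(16n)$, $\delta\le1$ and $h_0\le1$. The number $h_1\in(0,h_0)$ is arbitrary. Constants $C$ depend on none of these four numbers, and constants $C_\delta$ may depend on $\delta$. Take $w_i:=\delta^{i-1}$ for $1\le i\le n$, and set
\[
\Gamma_{h,\tau}:=\bS_h(I+\tau\gM)\bS_h\quad(0\le\tau\le\varepsilon),\qquad\Gamma_h:=\Gamma_{h,\varepsilon},\qquad\mu^h_t:=\mu_t^{\Gamma_h}.
\]
Since $\partial_h\Gamma_h=h^{-1}\bS_h\big(2\D+\varepsilon(\D\gM+\gM\D)\big)\bS_h$, we have
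\begin{equation}\label{GAMMADOT}
\frac1{2h}\,\bS_h^2\le\partial_h\Gamma_h\le\frac{3n}h\,\bS_h^2 .
\end{equation}

For given $t$ and $h$, we apply Lemma \ref{LEM_GAUSS} to $X=\X_t$ and to a path in two stages. It runs first through $\Gamma_{\rho,0}$, $0\le\rho\le h$, and then through $\Gamma_{h,\tau}$, $0\le\tau\le\varepsilon$. The correlations are thus switched on only during a short final stage, along which the score varies little. This is what allows $D_{x_{i-1}}F_i$ to be merely bounded.

Let $\zeta_{h,\tau}$ be the score at covariance $\Gamma_{h,\tau}$, and normalize it by
\[
Z_{h,\tau}:=h^{-1/2}\bS_h\zeta_{h,\tau},\qquad Z_h:=Z_{h,\varepsilon}.
\]
The first block of $Z_{h,\tau}$ is that of $\zeta_{h,\tau}$. By Lemma \ref{LEM_GAUSS}(i),
\begin{equation}\label{TRIVIAL}
\E|Z_{h,\tau}|^2\le N/h .
\end{equation}
Write $\iint$ for $\int_{h_1}^{h_0}\int_0^1dt\,dh$, let $\tn{Z}^2:=\iint\E|Z|^2$, and put
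\[
m_i^2:=1+\tn{Z_h^i}^2\quad(1\le i\le n),\qquad m_0:=0,\qquad m^2:=\sum_{i=1}^nm_i^2 .
\]
These numbers are finite by \eqref{TRIVIAL}. We bound them independently of $h_1$.

\medskip
\emph{Step 1: the score varies little during the second stage.} Let $\gamma:=1+4\varepsilon$. Then $\Gamma_{h/\gamma}\le\gamma\bS_{h/\gamma}^2\le\bS_h^2\le\Gamma_{h,\tau}$. Lemma \ref{LEM_GAUSS}(i) gives $\E|Z^i_{h,\tau}|^2\le\gamma^{2i-2}\,\E|Z^i_{h/\gamma}|^2$. We integrate, using \eqref{TRIVIAL} on $(h_1/\gamma,h_1)$, and find
\[
\tn{Z^i_{h,\tau}}^2\le\gamma^{2i-1}\big(\tn{Z^i_h}^2+N\log\gamma\big).
\]
Since $Z_h^i$ is a conditional expectation of $Z^i_{h,\tau}$, it follows that, for $0\le\tau\le\varepsilon$,
\begin{equation}\label{CLOSE}
\tn{Z^i_{h,\tau}-Z^i_h}^2=\tn{Z^i_{h,\tau}}^2-\tn{Z^i_h}^2\le C\varepsilon m_i^2,\qquad\tn{Z^i_{h,\tau}}\le Cm_i .
\end{equation}

\medskip
\emph{Step 2: dissipation in time.} Let $a^h(t,\y)$, $b^h(t,\y)$ and $\bar\gF^h(t,\y)$ be the conditional expectations of $a_t$, $b_t$ and $\gF(t,\X_t)$, given that $\X_t$ blurred with covariance $\Gamma_h$ equals $\y$. It\^o's formula for $g_{\Gamma_h}(\y-\X_t)$ gives, for almost every $t$,
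\[
\partial_t\mu^h=\dv_{y_1}\dv_{y_1}(a^h\mu^h)-\dv_{y_1}(b^h\mu^h)-\dv(\bar\gF^h\mu^h).
\]
Multiply by $\log\mu^h$ and integrate by parts, which is justified in Appendix \ref{APP}. Since $a^h\ge\lambda I$ and $|b^h|\le\Lambda$, we obtain
\begin{equation}\label{DISSIP}
\frac d{dt}H_t(\Gamma_h)\le-\lambda\,\E|Z^1_h|^2+C\big(1+\mathcal V^{1/2}\big)\big(\E|Z_h^1|^2\big)^{1/2}+J,
\end{equation}
where
\[
\mathcal V:=\int|D_{y_1}a^h|^2\mu^h,\qquad J:=\E\langle\gF(t,\X_t),\zeta_{h,\varepsilon}\rangle .
\]
By \eqref{GAMMADOT}, $\partial_h\Gamma_h\ge\frac12BB^*$. Lemma \ref{LEM_GAUSS}(iii), applied to the entries of $a_t$ along the path $h\mapsto\Gamma_h$, therefore gives
\[
\int_0^{h_0}\mathcal V\,dh\le2d_1\Lambda^2 .
\]
Moreover $H_0(\Gamma_h)\le C_\delta+C\log(1/h)$, which is integrable in $h$, and $H_1(\Gamma_h)\ge-C_\delta$ by the bound on second moments. Integrating \eqref{DISSIP}, we get
\begin{equation}\label{STEP2}
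\lambda m_1^2\le C_\delta+Cm_1+\iint J .
\end{equation}

\medskip
\emph{Step 3: the transport term.} By Lemma \ref{LEM_GAUSS}(iv), $J=-\psi(h)+J_1+J_2$. Here $\psi(h):=\int(\dv\gF^{\Gamma_h})\,\mu^h$, and $J_1,J_2$ are the contributions of the two stages. Put $\omega_0:=\omega(\sqrt{h_0})$.

For the second stage, $\partial_\tau\Gamma_{h,\tau}=\bS_h\gM\bS_h$. By Lemma \ref{LEM_MOLL},
\[
J_2=\int_0^\varepsilon\E\big\langle(\gA+\gR)\gM Z_{h,\tau},Z_h\big\rangle\,d\tau,
\]
with random matrices $\gA\in\mathcal A_w$ and $|\gR|\le C_\delta\omega_0$. We expand by \eqref{TWIST}, and observe that
\[
-\langle A_iM_iZ^i_{h,\tau},Z^i_h\rangle\le-\lambda|Z^i_h|^2+\Lambda|Z^i_{h,\tau}-Z^i_h|\,|Z^i_h| .
\]
With \eqref{CLOSE} this gives
\begin{equation}\label{J2}
\iint J_2\le\sum_{i=2}^nw_i\Big[-\varepsilon\lambda(m_i^2-1)+C\varepsilon^{3/2}m_i^2+Cm_i(m_{i-1}+m_{i-2})\Big]+C_\delta\omega_0m^2 .
\end{equation}

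For the first stage, $\partial_\rho\Gamma_{\rho,0}=2\rho^{-1}\bS_\rho\D\bS_\rho$, and the $i$-th block of $\bS_\rho\bS_h^{-1}$ is $(\rho/h)^{i-1/2}$. Lemma \ref{LEM_MOLL} at scale $\rho$ gives
\[
J_1=\sum_{i=2}^n\int_0^h2\rho^{i-2}h^{1-i}\,\E\big\langle\big((\gA+\gR)\D Z_{\rho,0}\big)_i,Z^i_h\big\rangle\,d\rho .
\]
There is no term $i=1$, so $\rho^{i-2}h^{1-i}\le1/h$ in each term. Let $\phi_l(\rho):=(\E|Z^l_{\rho,0}|^2)^{1/2}$. By \eqref{TRIVIAL}, $\int_0^{h_1}\phi_l\le C\sqrt{h_1}$. Hardy's inequality then gives, for each $t$,
\[
\Big\|\frac1h\int_0^h\phi_l\Big\|_{L^2(h_1,h_0)}\le2\|\phi_l\|_{L^2(h_1,h_0)}+C .
\]
By the Cauchy--Schwarz inequality and \eqref{CLOSE} with $\tau=0$,
\begin{equation}\label{J1}
\iint|J_1|\le C\sum_{i=2}^nw_im_im_{i-1}+C_\delta\omega_0m^2 .
\end{equation}

It remains to bound $\psi$. Both of its factors solve the heat equation in $h$, so
\[
\psi'(h)=-\int\big\langle\partial_h\Gamma_h\,\nabla\dv\gF^{\Gamma_h},\nabla\mu^h\big\rangle .
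\]
By Lemma \ref{LEM_MOLL} and \eqref{GAMMADOT},
\[
h_0|\psi(h_0)|\le C_\delta,\qquad h|\psi'(h)|\le C_\delta\,\omega(\sqrt h)\,h^{-1/2}\big(\E|Z_h|^2\big)^{1/2}.
\]
Now $\int_{h_1}^{h_0}|\psi|\,dh\le h_0|\psi(h_0)|+\int_{h_1}^{h_0}h|\psi'(h)|\,dh$. Hence, by \eqref{DINI},
\begin{equation}\label{J0}
\iint|\psi|\le C_\delta+C_\delta\Big(\int_0^1\omega(\sqrt h)^2\,\frac{dh}h\Big)^{1/2}m\le C_\delta m .
\end{equation}
This is the only use of \eqref{DINI}, apart from its consequence $\omega(0+)=0$.

\medskip
\emph{Step 4: conclusion.} Let $\mathcal M^2:=\sum_{i=1}^nw_im_i^2\ge1$. Since $w_i=\delta w_{i-1}$, we have $w_im_i(m_{i-1}+m_{i-2})\le2\sqrt\delta\,\mathcal M^2$. Also $m\le C_\delta\mathcal M$. Inserting \eqref{J2}, \eqref{J1} and \eqref{J0} in \eqref{STEP2}, we find
\[
\varepsilon\lambda\,\mathcal M^2\le\big(C\varepsilon^{3/2}+C\sqrt\delta+C_\delta\omega_0\big)\mathcal M^2+C_\delta\mathcal M .
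\]
Choose $\varepsilon$, then $\delta$, then $h_0$, so that each term in the bracket is at most $\varepsilon\lambda/4$. These numbers are now fixed, and constants may depend on them. We obtain $m\le C$, uniformly in $h_1$. By Lemma \ref{LEM_GAUSS}(ii) and \eqref{GAMMADOT},
\[
\int_0^1H_t(\Gamma_{h_1})\,dt\le\int_0^1H_t(\Gamma_{h_0})\,dt+\frac{3n}2\,m^2\le C .
\]
The second moments control the negative part of the entropy. Hence
\[
\int_0^1\!\int\mu_t^{h_1}\log^+\mu_t^{h_1}\,d\y\,dt\le C .
\]
Let $S$ be open with $|S|<1$. Splitting according to whether $\mu_t^{h_1}\le|S|^{-1/2}$, we get
\[
\int_0^1\!\int\one_S\,\mu_t^{h_1}\,d\y\,dt\le|S|^{1/2}+\frac C{\log(1/|S|)} .
\]
Letting $h_1\to0$ proves \eqref{UI} for open sets. The general case follows by outer regularity.
\end{proof}

\subsection{From entropy to $L^p$: proof of Theorem \ref{THM1}}

By \eqref{ZOOM} it suffices to take $r=1$. Let $\Phi(\eta)\le1$ be the supremum of $\E\int_s^{s+1}\one_S(t,\X_t)dt$ over all admissible processes and all Borel sets with $|S|\le\eta$. We claim that, for some constants $C_1>1$ and $\eta_0>0$,
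\begin{equation}\label{SELF}
\Phi(\eta)\le\tfrac12\,\Phi(C_1\eta),\qquad0<\eta\le\eta_0 .
\end{equation}

We may assume that $S$ is compact. Take an open set $S'\supset S$ with $|S'|\le2\eta$. Let $L\ge2$ be large and $\vartheta$ small, both to be fixed below, and suppose that $2\eta<\vartheta L^{-\nu}$. For $z\in S$, choose a Peano curve through $z$, and let $Q_\rho(z)$ be the cylinders centered at $z$ along it. The continuous function
\[
\rho\longmapsto|S'\cap Q_{L\rho}(z)|-\vartheta\rho^\nu
\]
is positive for small $\rho$ and negative at $1/L$. Let $\rho(z)$ be one of its zeros. Finitely many of the cylinders $Q_{\rho(z)}(z)$ cover $S$. Call them $Q_l$, with radii $\rho_l$, and put $U:=\bigcup_lLQ_l$. Lemma \ref{LEM_VITALI}(ii), applied to the $LQ_l$, gives
\[
|U|\le CL^\nu\vartheta^{-1}|S'|\le C_1\eta .
\]

Consider an admissible process started in $Q_l$ and run for a time $\rho_l^2$. By \eqref{MOMENT}, it leaves $LQ_l$ with probability at most $C/L^2$. Its expected time in $U$ is therefore at least $\rho_l^2(1-C/L^2)$. By \eqref{UI}, applied to $S\cap LQ_l$, its expected time in $S$ is at most $\rho_l^2\big(C/L^2+C/\log(1/\vartheta)\big)$. Fix $L$ and $\vartheta$ so that the second quantity is at most a quarter of the first.

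Now let $\tau_1$ be the first time at which $(t,\X_t)\in S$. Given $\tau_k$, let $l_k$ be the least index with $(\tau_k,\X_{\tau_k})\in Q_{l_k}$, and let $\tau_{k+1}$ be the first time in $S$ from $\tau_k+\rho_{l_k}^2$ on. The intervals $[\tau_k,\tau_k+\rho_{l_k}^2)$ with $\tau_k\le s+1$ are disjoint and lie in $[s,s+2]$. They contain all the times of $[s,s+1]$ spent in $S$. Conditioning at each $\tau_k$ and summing,
\[
\E\int_s^{s+1}\one_S(t,\X_t)\,dt\le\frac14\,\E\int_s^{s+2}\one_U(t,\X_t)\,dt\le\frac12\,\Phi(C_1\eta).
\]
This proves \eqref{SELF}.

Iterating, $\Phi(\eta)\le C\eta^\gamma$ for some $\gamma>0$. Take $p>\max(\nu,1/\gamma)$. If $\|f\|_{L^p}=1$, then
\[
\E\int_s^{s+1}|f|(t,\X_t)\,dt\le\int_0^\infty\Phi(v^{-p})\,dv\le\int_0^\infty\min(1,Cv^{-p\gamma})\,dv<\infty .
\]
Theorem \ref{THM1} is proved. \qed

\subsection{Proof of Corollary \ref{COR}}

(i) The argument is that of \cite[Section 2.6]{Kry80}. Let $a^k,b^k$ be mollifications in space of $a,b$. The corresponding martingale problems have coefficients that are continuous in $\x$ with linear growth, so they have solutions (\cite[Theorem 6.1.7]{SV79} and localization). These solutions are admissible, hence tight. Any limit inherits \eqref{KRYLOV}, first for continuous compactly supported $f$ and then for Borel $f$.

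In the martingale identity for a compactly supported test function, replace $(a^k,b^k)$ by $(a^l,b^l)$. By \eqref{KRYLOV}, the error is bounded by local $L^p$ norms of $a^k-a^l$ and $b^k-b^l$. Letting $k\to\infty$ and then $l\to\infty$ shows that the limit solves the martingale problem for $(a,b)$.

(ii) Apply It\^o's formula to mollifications of $u$ along the solution given by (i), stopped on leaving $U$. All the coefficients are locally bounded, so \eqref{KRYLOV} allows us to pass to the limit. This gives $u(s,\x)=\E[u(\tau,\X_\tau)-\int_s^\tau f(t,\X_t)dt]$.

(iii) By the strong Markov property, this function is a solution with $f=0$. The claim then follows from Theorem \ref{THM2}, whose proof does not use the corollary. \qed

\section{The Harnack inequality}\label{SEC_HARNACK}

\subsection{The growth lemma}

We need two facts on admissible processes. The first says that they follow a shrinking tube around any Peano curve with polynomially small probability. It is proved in Appendix \ref{APP}.

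\begin{lemma}[Tube estimate]\label{LEM_TUBE}
There are $r_1\in(0,1]$ and $k>0$ and, for each $L\ge1$, constants $K_L\ge L$ and $c_L>0$, with the following property. Let $\bth$ be a Peano curve and $0<\rho\le R\le r_1$. Let $\X$ be admissible, started at time $T-R^2$ from $\x$ with $|\T_R^{-1}(\x-\bth(T-R^2))|\le L$. Then
\[
\P\Big(\big|\T^{-1}_{\sqrt{T-t}}(\X_t-\bth(t))\big|\le K_L\text{ for all }t\in[T-R^2,T-\rho^2]\Big)\ge c_L(\rho/R)^k .
\]
\end{lemma}

From now on $L_0:=3e^{7C_0}$, with $C_0$ as in \eqref{FLOW}, and $K_1:=K_{L_0}$. The second fact says that sets of almost full measure are hit.

\begin{lemma}\label{LEM_HIT}
There are $K_2\ge3$ and $\delta_0\in(0,1)$ with the following property. Let $Q'=Q_\rho(t',\bth')$ with $\rho\le1$, and put $\rho':=\rho/K_2$. Let $S\subset Q'$ be compact with $|Q'\setminus S|\le2\delta_0|Q'|$. Then an admissible process started from $(s,\x)$, with $|s-t'|\le\rho'^2$ and $|\T_{\rho'}^{-1}(\x-\bth'(s))|\le K_1$, hits $S$ before leaving $\frac12Q'$ with probability at least $3/4$.
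\end{lemma}

\begin{proof}
By \eqref{MOMENT}, if $K_2$ is large, the process stays in $\frac12Q'$ during $[s,s+\rho'^2]$ with probability at least $7/8$. If it does so and misses $S$, it spends the whole interval in $Q'\setminus S$. By \eqref{KRYLOV}, this has probability at most $C(\delta_0K_2^\nu)^{1/p}$, which is less than $1/8$ for small $\delta_0$.
\end{proof}

Given $u$ and $M>0$, call a cylinder $Q'$ \emph{$M$-dense} if $|Q'\cap\{u>M\}|\ge(1-\delta_0)|Q'|$. Put $K_3:=K_1+1$.

\begin{lemma}[Growth lemma]\label{LEM_GROWTH}
Let $Q'=Q_\rho(t',\bth')$ and $\rho\le R\le r_1$. Let $u\ge0$ be a supersolution with source $f$ in a neighbourhood of the closure of $Q_{K_3R}(t',\bth')$, and suppose that $Q'$ is $M$-dense. If $s=t'-R^2$ and $|\T_R^{-1}(\x-\bth'(s))|\le L_0$, then
\[
u(s,\x)\ge c(\rho/R)^kM-CR^{2-\nu/p}\|f\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Choose a compact set $S\subset Q'\cap\{u>M\}$ with $|Q'\setminus S|\le2\delta_0|Q'|$. Apply Definition \ref{DEF_SOL} to
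\[
U:=\big(Q_{K_3R}(t',\bth')\cap\{t<t'+\rho^2\}\big)\setminus S .
\]
Use Lemma \ref{LEM_TUBE} up to time $t'-(\rho/K_2)^2$, and then Lemma \ref{LEM_HIT}. The process leaves $U$ through $S$ with probability at least $c(\rho/R)^k$. It leaves $U$ within time $2R^2$ in any case, so \eqref{KRYLOV} bounds the source term.
\end{proof}

\subsection{Proof of Theorem \ref{THM2}}

Let $Q=Q_r(t_0,\bth)$. Take $K_*:=6KK_3$, with $K$ from Lemma \ref{LEM_VITALI}, and $r_0:=r_1/K_*$. For $1\le s\le2$ set
\[
\cR_s:=\big\{(t,\x):\ |t-t_0|<sr^2,\ |\T_r^{-1}(\x-\bth(t))|<s\big\},\qquad Q=\cR_1\subset\cR_2\subset2Q .
\]
By Lemma \ref{LEM_VITALI}(i), cylinders of radius at most $3K_3r$ centered in $\cR_2$ are compactly contained in $K_*Q$. Thus $u$ is defined wherever we use it below. By \eqref{FLOW}, for $\rho\le r$,
\begin{equation}\label{MARGIN}
\text{a cylinder of radius $\rho$ centered in $\cR_s$ lies in $\cR_{s+C\rho/r}$,}
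\end{equation}
as long as $s+C\rho/r\le2$. For (i) and (ii) we may assume by homogeneity that
\[
\inf_{Q^-}u+r^{2-\nu/p}\|f\|_{L^p(K_*Q)}<1,
\]
and we fix $z_-=(t_-,\x_-)\in Q^-$ with $u(z_-)\le1$.

\medskip
\emph{Proof of} (i). We first note that dense cylinders are small. Let $Q_\rho(t',\bth')$ be $M$-dense and centered in $\cR_2$, with $\rho\le r$. Then $R^2:=t'-t_-$ lies in $[r^2,7r^2]$. By \eqref{FLOW}, $|\T_R^{-1}(\x_--\bth'(t_-))|\le L_0$. Lemma \ref{LEM_GROWTH} at $z_-$ gives
\begin{equation}\label{SMALL}
\rho\le C_3\,r\,M^{-1/k}.
\end{equation}

Let $M\ge M_0$, with $M_0$ large, and let $s':=s+C_4M^{-1/k}\le2$, with $C_4$ a large multiple of $C_3$. Let $z$ be a density point of $\{u>M\}$ lying in $\cR_s$, and let $\bth'$ be a Peano curve through $z$. Start from an $M$-dense cylinder $P_0=Q_{\rho_0}(t'_0,\bth')$ centered at $z$ and satisfying \eqref{SMALL}. Move backwards along $\bth'$ while doubling the radius:
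\[
P_l:=Q_{\rho_l}(t'_l,\bth'),\qquad\rho_{l+1}:=2\rho_l,\qquad t'_{l+1}:=t'_l-8\rho_l^2 .
\]
Since $t'_0-t'_{l+1}\le\frac83\rho_{l+1}^2$, we have $z\in2P_{l+1}$ and $P_{l+1}\subset Q_{4\rho_l}(t'_0,\bth')$.

Suppose that $P_l$ is $M$-dense and satisfies \eqref{SMALL}. Then $P_{l+1}\subset\cR_{s'}$ by \eqref{MARGIN}. Each point of $P_{l+1}$ satisfies the hypothesis of Lemma \ref{LEM_GROWTH} for $Q'=P_l$, with $2\rho_l<R<4\rho_l$. Hence
\[
u\ge cM-C>M/\Theta\quad\text{on }P_{l+1},
\]
for a constant $\Theta>1$, if $M_0$ is large. If $P_{l+1}$ is $M$-dense, then it satisfies \eqref{SMALL} as well, and we continue.

The radii double, so we reach a first cylinder $P_z$ which is not $M$-dense. It satisfies
\[
z\in2P_z,\qquad P_z\subset\cR_{s'},\qquad\big|P_z\cap\{M/\Theta<u\le M\}\big|\ge\delta_0|P_z| .
\]
Applying Lemma \ref{LEM_VITALI}(ii) to the cylinders $2P_z$, and using Lemma \ref{LEM_VITALI}(iii), we get
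\[
|\{u>M\}\cap\cR_s|\le C\,\big|\{M/\Theta<u\le M\}\cap\cR_{s'}\big| .
\]
The two sets in this inequality are disjoint subsets of $\{u>M/\Theta\}\cap\cR_{s'}$. Therefore
\[
|\{u>M\}\cap\cR_s|\le\frac C{C+1}\,|\{u>M/\Theta\}\cap\cR_{s'}| .
\]
We use this with $M=M_0\Theta^j$ and $s=s_j:=\frac32+C_4\sum_{l>j}(M_0\Theta^l)^{-1/k}$, for $j\ge1$. Then $s'=s_{j-1}$, and $s_0\le2$ if $M_0$ is large. By induction, there is $\kappa>0$ such that
\begin{equation}\label{TAIL}
|\{u>M\}\cap\cR_{3/2}|\le Cr^\nu M^{-2\kappa}\qquad\text{for all }M>0 .
\end{equation}
This implies (i).

\medskip
\emph{Proof of} (ii). Suppose that $u(z_1)\ge M_1$ for some $z_1\in Q$, with $M_1$ large. Put $M_j:=2^{j-1}M_1$ and $\rho_j:=C_5\,r\,M_j^{-2\kappa/\nu}$. By \eqref{TAIL}, we can fix $C_5$ so that $\{u>M_j/2\}$ has density at most $\delta_0$ in any cylinder of radius $\rho_j$ contained in $\cR_{3/2}$.

We construct points $z_j$ with $u(z_j)\ge M_j$ and $z_{j+1}\in P_j$, where $P_j$ is a cylinder of radius $\rho_j$ centered at $z_j$. If $M_1$ is large, then $\sum_j\rho_j/r$ is small, and \eqref{MARGIN} keeps all the $P_j$ in $\cR_{3/2}$.

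Given $z_j$, assume that $u\le2M_j$ on $P_j$. Choose a compact set $S\subset P_j\cap\{u\le M_j/2\}$ with $|P_j\setminus S|\le2\delta_0|P_j|$. Apply Definition \ref{DEF_SOL} to $-u$ and $U=\frac12P_j\setminus S$. Lemma \ref{LEM_HIT} and \eqref{KRYLOV} give
\[
M_j\le u(z_j)\le\frac34\cdot\frac{M_j}2+\frac14\cdot2M_j+C=\frac78M_j+C,
\]
which is false when $M_1$ is large. So $z_{j+1}$ exists for every $j$. This contradicts the local boundedness of $u$. Hence $\sup_Qu\le C$.

\medskip
\emph{Proof of} (iii). Let $P$ be a cylinder of radius $\rho\le r_0$, and let $P'$ be its forward shift along the same curve, so that $P=(P')^-$. Then $K_*P'\subset(K_*+2)P$. Apply (ii) in $P'$ to $u-\inf_{K_*P'}u$ and to $\sup_{K_*P'}u-u$, and add the two inequalities. This gives
\[
\osc_Pu\le(1-c)\osc_{(K_*+2)P}u+C\rho^{2-\nu/p}\|f\|_{L^p((K_*+2)P)} .
\]
Since $2-\nu/p>0$, iteration yields (iii). Finally, $\gF$ is locally bounded, so a cylinder of radius $\rho\le1$ contains the Euclidean ball of radius $c\rho^{2n-1}$ about its center, with $c$ locally uniform. This gives the last assertion. \qed

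\section{Counter example}\label{SEC_CE}

We prove Theorem \ref{THM3}. The example is the perturbed Peano system that disproves weak uniqueness in \cite{CM22}. We smooth it near the origin and read it as a failure of equicontinuity.

Let $g$ be smooth and odd, with $g(x)=x^\beta$ for $x\ge1/2$. Put $g_\eta(x):=\eta^\beta g(x/\eta)$. The $\beta$-H\"older seminorm of $g_\eta$ does not depend on $\eta$, and its derivatives are bounded for each $\eta$. The solution of \eqref{SYST} started from $\eta e_j$ at time $0$ satisfies
\[
X^j_t=\eta+\int_0^t\frac{(t-s)^{j-i}}{(j-i)!}\,g_\eta(X^j_s)\,ds+G_t,\qquad G_t:=\int_0^t\frac{(t-s)^{j-1}}{(j-1)!}\,dW_s .
\]
Let $m:=(j-i+1)/(1-\beta)$. The condition on $\beta$ is equivalent to $m<j-\frac12$. Hence $G_t=o(t^m)$ almost surely as $t\to0$. Define $c>0$ by
\[
c^\beta\int_0^1\frac{(1-s)^{j-i}}{(j-i)!}\,s^{m\beta}\,ds=2c .
\]
Choose $T>0$ so that the event $\{|G_t|\le ct^m\text{ for all }t\le T\}$ has probability at least $3/4$. Neither $c$ nor $T$ depends on $\eta$.

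On this event, suppose that $t\le T$ and that $X^j_s\ge\eta/2+cs^m$ for all $s\le t$. Since $m\beta+j-i+1=m$, the equation gives
\[
X^j_t\ge\eta+2ct^m-ct^m=\eta+ct^m .
\]
By continuity, $X^j$ never reaches the curve $\eta/2+ct^m$ on $[0,T]$. Thus $\P(X^j_T\ge cT^m)\ge3/4$.

Let $\varphi$ be smooth and odd, with $|\varphi|\le1$ and $\varphi=1$ on $[cT^m,\infty)$. Then $u_\eta(t,\x):=\E_{t,\x}[\varphi(X^j_T)]$ is a smooth solution, odd in $\x$, with $|u_\eta|\le1$. Since $u_\eta(0,\eta e_j)\ge\frac34-\frac14=\frac12$, the theorem follows. \qed

\appendix
\section{Proof of the Technical Lemmas \ref{LEM_GAUSS} and \ref{LEM_TUBE}}\label{APP}

\subsection{Proof of Lemma \ref{LEM_GAUSS} (Gaussian identities)}

Fix an invertible $\Gamma$. The convolution of $g_\Gamma$ with a measure having moments of all orders is a Schwartz function. Since $\mu$ gives mass at least $1/2$ to some ball, $\mu^\Gamma(\y)\ge ce^{-C|\y|^2}$. Let $Y$ be $X$ blurred with covariance $\Gamma$. Jensen's inequality gives
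\[
\exp\Big(\tfrac12\E\big[|\Gamma^{-1/2}(X-\y)|^2\,\big|\,Y=\y\big]\Big)\le\frac{g_\Gamma(0)}{\mu^\Gamma(\y)} .
\]
Hence $\log\mu^\Gamma$ grows at most quadratically, and $\nabla\log\mu^\Gamma$ and $\nabla\chi_\tau$ at most linearly. These bounds are uniform when the moments of $\mu$ are bounded and $\Gamma$ stays in a compact set of invertible matrices. They justify the differentiations and integrations by parts below and in Proposition \ref{PROP_UI}.

Write $\mathcal L:=\frac12\tr(\dot\Gamma D^2)$. Any convolution with $g_{\Gamma(\tau)}$ solves $\partial_\tau v=\mathcal Lv$.

(i) We have $\zeta_\tau=-\Gamma^{-1}\E[G_\tau|Y_\tau]$, which gives the bound. The second claim restates the identity $\nabla\mu^{\Gamma(\tau')}=(\nabla\mu^{\Gamma(\tau)})*g_{\Gamma(\tau')-\Gamma(\tau)}$.

(ii) Multiply $\partial_\tau\mu^\Gamma=\mathcal L\mu^\Gamma$ by $\log\mu^\Gamma$ and integrate by parts.

(iii) Both $\mu^\Gamma$ and $\chi_\tau\mu^\Gamma$ solve the heat equation. Therefore
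\[
(\partial_\tau-\mathcal L)(\chi_\tau^2\mu^\Gamma)=-\langle\dot\Gamma\nabla\chi_\tau,\nabla\chi_\tau\rangle\,\mu^\Gamma,
\]
and we integrate in space.

(iv) The product rule gives $(\partial_\tau-\mathcal L)(\gF^\Gamma\mu^\Gamma)=-D\gF^\Gamma\,\dot\Gamma\,\nabla\mu^\Gamma$. Consider
\[
\Psi(\tau):=\E\langle\gF^\Gamma(Y_\tau),\zeta_{\tau_1}\rangle=\int\big\langle(\gF^\Gamma\mu^\Gamma)*g_{\Gamma(\tau_1)-\Gamma},\nabla\log\mu^{\Gamma(\tau_1)}\big\rangle .
\]
Then $\Psi'(\tau)=-\E\langle D\gF^\Gamma(Y_\tau)\dot\Gamma\zeta_\tau,\zeta_{\tau_1}\rangle$. An integration by parts gives $\Psi(\tau_1)=-\int(\dv\gF^{\Gamma(\tau_1)})\mu^{\Gamma(\tau_1)}$. By dominated convergence, $\Psi(0+)=\E\langle\gF(X),\zeta_{\tau_1}\rangle$. \qed

\subsection{Proof of Lemma \ref{LEM_TUBE} (tube estimate)}

We use the matrices of Section \ref{SEC_GAUSS}, now with the large weights $w_i:=\delta^{i-n-1}$, $1\le i\le n$. Put $\Sigma:=I+\gM$, so that $I\le\Sigma\le5I$. For $\gA\in\mathcal A_w$ and $q\in\R^N$, \eqref{TWIST} and \A{H} give
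\begin{align*}
\langle\gA\Sigma q,q\rangle&\le\sum_{i=2}^nw_i\Big(-\lambda|q_i|^2+3\Lambda|q_i|\big(|q_{i-1}|+|q_{i-2}|\big)\Big)\\
&\le\big(-\lambda+C\sqrt\delta\big)\sum_{i=1}^nw_i|q_i|^2+\lambda w_1|q_1|^2,
\end{align*}
with $C$ independent of $\delta$. Since $w_i\ge1/\delta$ and $|\D\Sigma|\le5n$, we can fix $\delta$ so that
\begin{equation}\label{LYAP}
\langle(\D+\gA)\Sigma q,q\rangle\le-\langle\Sigma q,q\rangle+\lambda w_1|q_1|^2 .
\end{equation}
From now on constants may depend on $\delta$.

Let $h:=T-t$ and set
\[
\xi_t:=\bS_h^{-1}(\X_t-\bth(t)),\qquad q_t:=\Sigma^{-1}\xi_t,\qquad V_t:=\langle\xi_t,q_t\rangle .
\]
By \eqref{APPROX_LIP} with $r=\sqrt h$,
\[
d\xi_t=h^{-1}\big((\D+\gA_t)\xi_t+e_t\big)dt+h^{-1/2}B(b_t\,dt+\sigma_t\,dW_t),
\]
where $\gA_t\in\mathcal A_w$ and $|e_t|\le C\omega(r_1)(1+|\xi_t|)$. Choose $r_1$ so small that $2|\langle e_t,q_t\rangle|\le1+V_t$. By It\^o's formula and \eqref{LYAP}, for some constant $C_2$,
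\[
\text{drift of }V\le h^{-1}\big(-V+C_2+C_2|q_1|^2\big),\qquad\frac{d\langle V\rangle}{dt}\ge8\lambda h^{-1}|q_1|^2 .
\]

Let $\gamma:=\max(1,C_2/(4\lambda))$, let $\ell\ge C_2+1$, and put $\phi_t:=e^{-\gamma V_t}-e^{-\gamma\ell}$. The quadratic variation compensates the term $C_2|q_1|^2$, so that
\[
\text{drift of }\phi\ge h^{-1}\gamma\,e^{-\gamma V}(V-C_2).
\]
The right-hand side is nonnegative when $V\ge C_2$. When $V\le C_2$, we have $\phi\ge\frac12e^{-\gamma V}$, so it is at least $-2\gamma C_2\,\phi/h$. Put $k:=4\gamma C_2$. Then $h^{-k/2}\phi_t$, stopped when $V$ reaches $\ell$, is a bounded submartingale on $[T-R^2,T-\rho^2]$.

The initial value of $V$ is at most $CL^2$. Take $\ell:=\max(C_2,CL^2)+1$. Since $\phi=0$ at the stopping time and $\phi\le1$ before it,
\[
\rho^{-k}\,\P\big(V<\ell\text{ on }[T-R^2,T-\rho^2]\big)\ge\tfrac12R^{-k}e^{-\gamma CL^2}.
\]
Finally, $V<\ell$ implies $|\T^{-1}_{\sqrt h}(\X_t-\bth(t))|\le C\sqrt\ell$. This proves the lemma, with $K_L:=\max(L,C\sqrt\ell)$. \qed

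\end{document}
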